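\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Maximal Spectral Gap Rigidity\\ under a Lower Ricci Curvature Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Cheng's theorem, the first eigenvalue of a large closed $n$-manifold with Ricci curvature at least $-(n-1)$ is at most $(n-1)^2/4+o(1)$. We show that manifolds of growing volume which attain this bound asymptotically converge to hyperbolic space in the sense of Benjamini and Schramm. No upper curvature bound or non-collapsing hypothesis is needed. The proof bounds the mean volume deficit of balls linearly by the spectral deficit. As applications, we obtain stability theorems for the maximal bottom of the spectrum and for the maximal volume entropy, with the optimal rate and without a diameter bound.
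\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

The first positive eigenvalue $\lambda_1(M)$ of the Laplacian governs the mixing of heat and the isoperimetry of a closed Riemannian manifold $M^n$. Suppose that $\Ric_M\ge-(n-1)$, and let
\[
\lambda_*=\frac{(n-1)^2}{4}
\]
be the bottom of the spectrum of the hyperbolic space $\HH^n$. Cheng \cite{Ch} proved that $\lambda_1(M)\le\lambda_*+C(n)\diam(M)^{-2}$ when $\diam(M)\ge1$. Hide and Magee \cite{HM} found closed hyperbolic surfaces of growing genus with $\lambda_1\to1/4$, so the bound can be attained asymptotically.

For regular graphs the analogous equality case is understood. Ab\'ert, Glasner and Vir\'ag \cite{AGV} showed that a large graph with an almost optimal spectral gap looks like a tree around most of its vertices. In constant curvature there is a counterpart, the theorem of Gekhtman and Levit \cite{GL} on critical exponents of invariant random subgroups. In both settings the local model is given in advance, and the issue is to exclude short loops.

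In variable curvature the known results concern coverings. Let $X$ be the universal cover of $M$, let $\lambda_0(X)$ be the bottom of its $L^2$ spectrum, and let $h(X)=\lim_{r\to\infty}r^{-1}\log\vol B(x,r)$ be its volume entropy. Then $2\sqrt{\lambda_0(X)}\le h(X)\le n-1$. X.~Wang \cite{W} proved that $\lambda_0(X)=\lambda_*$ forces $X=\HH^n$. Ledrappier and Wang \cite{LeW} reached the same conclusion from $h(X)=n-1$, and Liu \cite{Liu} gave a short proof. Chen, Rong and Xu \cite{CRX} showed that if $\diam(M)\le D$ and $h(X)\ge n-1-\eps(n,D)$, then $M$ is diffeomorphic and close to a hyperbolic manifold. These theorems were carried over to $\mathsf{RCD}^*$ spaces in \cite{CDN} and \cite{CX}.

The stability results in \cite{CRX,CDN,CX} are proved by compactness. They give no rate, and they need the diameter bound, so they do not apply to the extremal sequences in Cheng's theorem. This leaves two questions.
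\begin{itemize}
\item[(A)] Must a closed manifold of large volume with $\Ric\ge-(n-1)$ and $\lambda_1$ close to $\lambda_*$ look like $\HH^n$ around most of its points?
\item[(B)] Are the equalities $\lambda_0(X)=\lambda_*$ and $h(X)=n-1$ stable without a diameter bound, and at what rate?
\end{itemize}
We have not seen these recorded as formal conjectures, but to our knowledge both were open. We answer them here.

Throughout, $M$ is a closed connected manifold of dimension $n\ge2$ with $\Ric\ge-(n-1)$, and $X\to M$ is a normal Riemannian covering. The case $X=M$ is allowed. Balls are taken in $X$, and $V(R)$ is the volume of a ball of radius $R$ in $\HH^n$. The \emph{volume deficit}
\[
\delta_R(y)=1-\frac{\vol B(y,R)}{V(R)}\in[0,1]
\]
is a function on $M$. It is small exactly when the ball is close to a hyperbolic one, see Section \ref{ssec-comparison}. Let $\Pi_\lambda(x,y)$ be the kernel of the spectral projection of $-\Delta$ on $L^2(X)$ onto $[0,\lambda)$, and put
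\[
\cN(\lambda)=\fint_M\Pi_\lambda(y,y)\,dy .
\]
If $X=M$, this is the number of eigenvalues below $\lambda$ divided by $\vol M$. Our main theorem is the following.

\begin{thm}\label{thm-main}
There is $C=C(n)$ such that, for all $R\ge1$, $L\ge2$ and $0\le\lambda\le\lambda_*$,
\[
\fint_M\delta_R\le e^{CR}\Big(\lambda_*-\lambda+\frac{\log L}{L}+\cN(\lambda)\sup_{x\in X}\vol B(x,L)\Big).
\]
\end{thm}

A sequence $M_i$ \emph{Benjamini--Schramm converges} to $\HH^n$ if, for all $R,\eta>0$, the points whose $R$-ball is $\eta$-Gromov--Hausdorff close to a hyperbolic $R$-ball fill a fraction of $\vol M_i$ that tends to $1$. Taking $X=M$ in Theorem \ref{thm-main} answers (A).

\begin{cor}\label{cor-BS}
Let $M_i$ be closed $n$-manifolds with $\Ric\ge-(n-1)$.
\begin{itemize}
\item[(i)] If $\vol M_i\to\infty$ and $\liminf\lambda_1(M_i)\ge\lambda_*$, then $M_i$ Benjamini--Schramm converges to $\HH^n$.
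\item[(ii)] The same conclusion holds if $\cN_{M_i}(\lambda)\to0$ for every $\lambda<\lambda_*$.
\item[(iii)] The converse of {\rm(ii)} holds if the volumes of unit balls in $M_i$ are bounded below.
\end{itemize}
\end{cor}

The estimate is effective for a single manifold, and it also answers the spectral half of (B).

\begin{cor}\label{cor-rate}
There is $C=C(n)$ such that the following hold for all $R\ge1$.
\begin{itemize}
\item[(i)] If $X=M$ and $\vol M\ge e^e$, then
\[
\fint_M\delta_R\le e^{CR}\Big((\lambda_*-\lambda_1(M))_++\frac{\log\log\vol M}{\log\vol M}\Big).
\]
\item[(ii)] For every normal covering $X$,
\[
\fint_M\delta_R\le e^{CR}\big(\lambda_*-\lambda_0(X)\big).
\]
\end{itemize}
\end{cor}

Thus if $\lambda_1(M)\ge\lambda_*$ and the volume is large, most balls of radius $c(n)\log\log\vol M$ have almost hyperbolic volume. The same double logarithm appears in \cite{AGV}. For the volume entropy we prove:

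\begin{thm}\label{thm-entropy}
There is $C=C(n)$ such that, for every normal covering $X$ and all $R\ge1$,
\[
\min_M\delta_R\le e^{CR}\big(n-1-h(X)\big),\qquad
\fint_M\delta_R\le e^{C(R+\diam M)}\big(n-1-h(X)\big).
\]
\end{thm}

The linear rate in Corollary \ref{cor-rate}(ii) and Theorem \ref{thm-entropy} is optimal. Indeed, dilate a closed hyperbolic manifold by the factor $1+\eta$. On its universal cover, $\delta_R$, $\lambda_*-\lambda_0$ and $n-1-h$ are all comparable to $\eta$ as $\eta\downarrow0$.

The topological conclusion of \cite{CRX} cannot hold without a diameter bound. For $n\ge4$, Gromov and Thurston \cite{GT} constructed closed manifolds with curvature in $[-1,-1+\eta]$ that carry no hyperbolic metric, and their universal covers satisfy $\lambda_0\ge(1-\eta)\lambda_*$ by \cite{Mc}. We make no claim about the optimality of the last term in Corollary \ref{cor-rate}(i), and we treat only smooth manifolds.

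All of these results come from one inequality. An \emph{admissible pair} consists of a family of probability densities $K(\cdot,y)$ on $X$ and a probability density $\varphi$ on $M$. Its \emph{deficit} $\eps(K,\varphi)$ measures how far $K$ is from behaving like the Poisson kernel of $\HH^n$. See Section \ref{ssec-admissible} for the definitions.

\begin{thm}\label{thm-key}
For every $\Lambda$-admissible pair $(K,\varphi)$ and every $R\ge1$,
\[
\int_M\delta_R\,\varphi\le e^{C(n,\Lambda)R}\,\eps(K,\varphi).
\]
\end{thm}

Our starting point is the mechanism of Liu \cite{Liu} and of Connell, Dai, N\'u\~nez-Zimbr\'on, Perales, Su\'arez-Serrato and Wei \cite{CDN}. A comparison inequality that is saturated on average must be saturated on some ball. This produces a Busemann-type function $b$ with $|\nabla b|=1$ and $\Delta b=n-1$, and Bochner's formula then gives $\Hess b=g-db\otimes db$. In \cite{CDN} the good ball is moved to a base point by deck transformations, a limit is taken, and cocompactness is used again to identify the resulting warped product. Neither use of compactness is available to us.

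We therefore keep the whole family of approximate Busemann functions $b_x=-\frac1{n-1}\log K(x,\cdot)$, and prove the Hessian identity for it in the mean square. This computation is an integrated form of the sharp gradient estimate of Li and Wang \cite{LiW}, which was also used in \cite{W}. The way the spectrum enters goes back to Ledrappier's inequality between $\lambda_0$ and the Brownian entropy \cite{Le}.

Because $K(\cdot,y)$ has total mass one, the gradients $\nabla b_x(y)$ have mean zero and almost isotropic covariance. Averaging a quadratic expression in $e^{b_x}$, in the spirit of \cite{BCG}, then gives an almost radial function centered at $y$. The divergence theorem for this function yields a differential inequality for the volume deficit that is valid down to radius zero. This is what excludes collapsing. The errors along a single geodesic have size $\sqrt\eps$. As in \cite{Co} we average over the geodesic flow, and we show that these errors cancel to first order. This gives the linear rate.

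Section \ref{sec-prelim} collects the comparison results that we use. In Section \ref{sec-Busemann} we construct admissible pairs from the spectrum and from the entropy, and we estimate the Hessian. The cancellation along the geodesic flow is proved in Section \ref{sec-flow}, and Theorem \ref{thm-key} in Section \ref{sec-volume}. Section \ref{sec-proofs} derives the remaining statements.

\section{Preliminaries}\label{sec-prelim}

We write $Q=n-1$, and we denote the deck group of $X\to M$ by $\Gamma$. Objects on $X$ that are $\Gamma$-invariant are identified with objects on $M$. If $F\ge0$ on $X\times X$ is invariant under the diagonal action of $\Gamma$, then splitting $X$ into fundamental domains gives
\begin{equation}\label{eq-transport}
\int_M\int_XF(x,y)\,dx\,dy=\int_M\int_XF(x,y)\,dy\,dx .
\end{equation}

\subsection{Volume and Laplacian comparison}\label{ssec-comparison}

Let $A=V'$ be the area of a sphere in $\HH^n$. For a unit vector $v\in S_yX$, let $\gamma_v$ be the geodesic with initial velocity $v$. Before the cut point of $\gamma_v$, let $\theta(r,v)$ be the volume density in polar coordinates divided by the hyperbolic one. From the cut point on, put $\theta(r,v)=0$. By the Bishop--Gromov theorem, $\theta$ is nonincreasing in $r$ and takes values in $[0,1]$.

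Let $q$ be a smooth function on $X$. Testing $\Delta q$ against Lipschitz functions of $d(y,\cdot)$ gives, for almost every $r$,
\begin{equation}\label{eq-polar}
A(r)\fint_{S_yX}\theta(r,v)\,(q\circ\gamma_v)'(r)\,dv
=\int_0^rA(t)\fint_{S_yX}\theta(t,v)\,\Delta q(\gamma_v(t))\,dv\,dt .
\end{equation}
The Laplacian comparison theorem says that $d_x=d(x,\cdot)$ satisfies
\begin{equation}\label{eq-lap}
\Delta d_x=Q\coth d_x-\cD_x
\end{equation}
as distributions, where $\cD_x$ is a nonnegative Radon measure.

By Cheeger and Colding \cite{CC1,CC2}, if $\delta_R(y)\to0$ along a sequence of manifolds, then $B(y,R)$ converges to the hyperbolic $R$-ball in the Gromov--Hausdorff sense. By Colding \cite{Co}, pointed convergence to $\HH^n$ implies $\delta_R(y)\to0$ for every $R$. Hence Benjamini--Schramm convergence of $M_i$ to $\HH^n$ is equivalent to
\begin{equation}\label{eq-BS}
\fint_{M_i}\delta_R\longrightarrow0\qquad\text{for every }R>0 .
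\end{equation}

Put $\beta(r)=\sup_x\vol B(x,r)$. We need a standard lower bound for the volume growth.

\begin{lem}\label{lem-growth}
There is $c>0$, depending on $X$, such that $\vol B(y,r)\ge ce^{h(X)r}$ for all $y\in X$ and $r\ge1$.
\end{lem}

\begin{proof}
Let $v_0=\inf_x\vol B(x,1)>0$. The balls of radius $r'+2$ centered at a maximal $2$-separated subset of $B(x,r)$ cover $B(x,r+r')$. So $\beta(r+r')\le\beta(r+1)\beta(r'+2)/v_0$. Thus $\beta(r+3)/v_0$ is submultiplicative, and hence at least $e^{h(X)r}$. Finally, $\vol B(y,r+\diam M)\ge\beta(r)$ for every $y$.
\end{proof}

\subsection{The heat kernel}

The heat kernel $p_t(x,y)$ of $X$ is positive, symmetric and $\Gamma$-invariant, and it has total mass one. By Li and Yau \cite{LY}, every positive solution $u$ of the heat equation on $(0,\infty)\times X$ satisfies
\begin{equation}\label{eq-LY}
\frac{|\nabla u|^2}{u}\le2\partial_tu+2n^2u\qquad(t\ge1).
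\end{equation}
Since $M$ is closed, interior estimates and the parabolic Harnack inequality give constants $C_j(M)$ with
\begin{equation}\label{eq-interior}
|\nabla^ju(t,y)|\le C_j(M)\,u(t+1,y)\qquad(t\ge1).
\end{equation}
By \eqref{eq-lap}, the function $\varrho=(1+d_x^2)^{1/2}$ satisfies $\Delta\varrho\le2n$. So $\Delta e^{c\varrho}\le(c^2+2nc)e^{c\varrho}$ for $c\ge0$, and the maximum principle gives
\begin{equation}\label{eq-moment}
\int_Xe^{c\,d(x,y)}p_t(x,y)\,dy\le e^{c+(c^2+2nc)t}.
\end{equation}

\section{Construction of Busemann-type functions}\label{sec-Busemann}

\subsection{Admissible pairs}\label{ssec-admissible}

Derivatives of functions on $X\times X$ are always taken in the second variable.

\begin{defn}\label{def-admissible}
Let $\Lambda\ge1$. A \emph{$\Lambda$-admissible pair} consists of a smooth positive function $\varphi$ on $M$ with $\int_M\varphi=1$, and a continuous positive $\Gamma$-invariant function $K$ on $X\times X$, smooth in the second variable, such that:
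\begin{itemize}
\item[(i)] $\int_XK(x,y)\,dx=1$ for every $y$;
\item[(ii)] $|\nabla\log K|\le\Lambda$ and $|\nabla\log\varphi|\le\Lambda$;
\item[(iii)] for every $j$, the function $|\nabla^jK|/K$ is bounded.
\end{itemize}
\end{defn}

Condition (iii) serves only to justify differentiation under the integral sign. Its bounds enter no estimate. For a $\Gamma$-invariant function $F$ on $X\times X$ we set
\[
d\nu_y(x)=K(x,y)\,dx,\qquad \EE F=\int_M\varphi(y)\int_XF(x,y)\,d\nu_y(x)\,dy .
\]
We also put
\[
b=-\frac1Q\log K,\qquad a=|\nabla b|^2,\qquad\tau=\frac{\Delta K}{K},\qquad\omega=\nabla\log\varphi ,
\]
and we write $b_x=b(x,\cdot)$. The \emph{deficit} of the pair is
\begin{equation}\label{eq-deficit}
\eps(K,\varphi)=\big(Q^2-\EE|\nabla\log K|^2\big)_++\EE\tau^2+\EE|\omega|^2 .
\end{equation}
The model is the Poisson kernel of $\HH^n$, with $x$ on the sphere at infinity. There $b_x$ is a Busemann function, $a=1$ and $\tau=0$.

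A direct computation gives
\begin{equation}\label{eq-Deltab}
\Delta b=Qa-\tau/Q .
\end{equation}
Differentiating (i) once and twice, we find that for every $y$
\begin{equation}\label{eq-moments}
\int\nabla b\,d\nu_y=0,\qquad\int\tau\,d\nu_y=0,\qquad\int\Hess b\,d\nu_y=Q\int db\otimes db\,d\nu_y .
\end{equation}
Let $Y_x(y)$ be a $\Gamma$-invariant family of vector fields, bounded together with its derivatives. The divergence theorem on $M$, applied to $\varphi\int KY_x\,dx$, gives
\begin{equation}\label{eq-ibp}
\EE\dv Y=\EE\la Y,Q\nabla b-\omega\ra .
\end{equation}

\subsection{A pair obtained from the spectrum}

In this subsection and the next, $C$ depends only on $n$.

\begin{prop}\label{prop-spectrum}
Let $0\le\lambda\le\lambda_*$ and $L\ge2$, and suppose that $\kappa=6n(\log L)/L$ is at most $1$. Then there is a $\Lambda(n)$-admissible pair with $\varphi=1/\vol M$ and
\[
\eps(K,\varphi)\le C\Big(\lambda_*-\lambda+\frac{\log L}{L}+\cN(\lambda)\beta(L)\Big).
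\]
\end{prop}

\begin{proof}
We take the symmetric kernel
\[
K(x,y)=\int_0^\infty\kappa e^{-\kappa t}p_{t+1}(x,y)\,dt .
\]
It satisfies (i), and (iii) follows from \eqref{eq-interior}. Integration by parts in $t$ gives $\Delta K=\kappa K-\kappa p_1$. By Cauchy--Schwarz and \eqref{eq-LY},
\[
\frac{|\nabla K|^2}{K}\le\int_0^\infty\kappa e^{-\kappa t}\frac{|\nabla p_{t+1}|^2}{p_{t+1}}\,dt\le2\Delta K+2n^2K\le(2+2n^2)K .
\]
This is (ii).

Inequality \eqref{eq-LY} also gives $p_{t+1}\ge e^{-n^2t}p_1$, so that $0\le\kappa p_1/K\le\kappa+n^2$. Since $\tau=\kappa-\kappa p_1/K$ and $\EE[\kappa p_1/K]=\kappa$, we get
\[
\EE\tau^2\le(1+n^2)\kappa .
\]

It remains to bound $\EE|\nabla\log K|^2$ from below. Apply \eqref{eq-moment} with $c=\kappa/(6n)$, for which $c^2+2nc\le\kappa/2$. It gives $\int e^{c\,d(x,y)}K(x,y)\,dy\le C$, and therefore
\begin{equation}\label{eq-tail}
\int_{d(x,y)\ge L}K(x,y)\,dy\le Ce^{-cL}=C/L .
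\end{equation}
Let $S(x,y)$ be $\sqrt{K(x,y)}$ if $d(x,y)<L$, and $0$ otherwise. By Cauchy--Schwarz and the Schur test, the integral operator with kernel $S$ has norm at most $\beta(L)^{1/2}$ on $L^2(X)$. Hence, by \eqref{eq-transport},
\[
\fint_M\|\Pi_\lambda S(x,\cdot)\|_2^2\,dx=\fint_M\|S\,\Pi_\lambda(y,\cdot)\|_2^2\,dy\le\beta(L)\fint_M\Pi_\lambda(y,y)\,dy=\beta(L)\cN(\lambda).
\]
The function $F_x=\sqrt{K(x,\cdot)}$ lies in $W^{1,2}(X)$ and has unit $L^2$ norm. So $\|\nabla F_x\|_2^2\ge\lambda(1-\|\Pi_\lambda F_x\|_2^2)$. Using \eqref{eq-transport} again, together with \eqref{eq-tail}, we conclude that
\[
\EE|\nabla\log K|^2=4\fint_M\|\nabla F_x\|_2^2\,dx\ge4\lambda\big(1-2\beta(L)\cN(\lambda)-C/L\big).
\]
Since $Q^2=4\lambda_*$ and $\omega=0$, the proposition follows.
\end{proof}

\subsection{A pair obtained from the volume entropy}

Here we average the defect in the Laplacian comparison, as in \cite{Liu,CDN}.

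\begin{prop}\label{prop-entropy}
Suppose that $h=h(X)\ge Q-\frac12$. For every $s\in(h,n)$ there is a $\Lambda(n)$-admissible pair with deficit at most $C\eps_s$, where $\eps_s\to Q-h$ as $s\downarrow h$.
\end{prop}

\begin{proof}
Put $k_x=e^{-sd_x}$, and define on $M$
\[
w_0=\int_Xk_x\,dx,\qquad r_0=\int_X(\coth d_x-1)k_x\,dx,\qquad\mu=\int_Xk_x\cD_x\,dx .
\]
The function $w_0$ is finite because $s>h$, and it is Lipschitz. By Bishop's inequality, $r_0\le C$. By Lemma \ref{lem-growth}, $w_0\to\infty$ uniformly as $s\downarrow h$. So the number
\[
\eps_s=|Q-s|+Q\sup_M(r_0/w_0)
\]
tends to $Q-h$.

By \eqref{eq-lap}, $\Delta k_x=sk_x\cD_x+s(s-Q\coth d_x)k_x$. Testing against a cut-off function and integrating in $x$, we see that $\mu$ is a finite measure on $M$ and that
\[
\Delta w_0=s\mu-s(Q-s)w_0-sQr_0 .
\]
We test this equation against $w_0$ and obtain
\begin{equation}\label{eq-energy}
\int_M|\nabla w_0|^2+s\int_Mw_0\,d\mu\le s\,\eps_s\int_Mw_0^2 .
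\end{equation}
The measure $\mathfrak m=\int|\Delta k_x|\,dx$ is at most $s\mu+s\eps_sw_0\vol$. It therefore satisfies
\begin{equation}\label{eq-mass}
\int_Mw_0\,d\mathfrak m\le C\eps_s\int_Mw_0^2 .
\end{equation}

We now regularize and normalize. Let
\[
K_0(x,\cdot)=\int_1^2e^{t\Delta}k_x\,dt,\qquad w=\int_XK_0(x,\cdot)\,dx=\int_1^2e^{t\Delta}w_0\,dt,
\]
and put
\[
K=\frac{K_0}{w},\qquad\varphi=\frac{w^2}{\int_Mw^2}.
\]
Since $\log k_x$ is $s$-Lipschitz, \eqref{eq-moment} and Jensen's inequality give $C^{-1}k_x\le e^{t\Delta}k_x\le Ck_x$ for $0\le t\le3$. So $K_0$ is comparable to $k_x$, and $w$ is comparable to $w_0$. Moreover $\Delta K_0=e^{2\Delta}k_x-e^{\Delta}k_x$ is bounded in absolute value by $CK_0$. As in the previous proof, \eqref{eq-LY} gives $|\nabla K_0|\le CK_0$, and hence $|\nabla w|\le Cw$. Together with \eqref{eq-interior}, this shows that the pair is $\Lambda(n)$-admissible.

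The heat flow on $M$ decreases the Dirichlet energy. So \eqref{eq-energy} gives
\[
\EE|\omega|^2=\frac{4\int_M|\nabla w|^2}{\int_Mw^2}\le C\eps_s .
\]
Next, $\int|\Delta K_0|\,dx\le\int_1^2e^{t\Delta}\mathfrak m\,dt$. By the symmetry of the heat kernel and \eqref{eq-mass},
\[
\EE\Big(\frac{\Delta K_0}{K_0}\Big)^2\le C\,\EE\frac{|\Delta K_0|}{K_0}
\le\frac{C}{\int_Mw^2}\int_Mw_0\int_X|\Delta K_0|\,dx\,dy
\le\frac{C\int_Mw\,d\mathfrak m}{\int_Mw^2}\le C\eps_s .
\]
We have
\[
\tau=\frac{\Delta K_0}{K_0}-\frac{\Delta w}{w}-\la\nabla\log K,\omega\ra,\qquad\frac{\Delta w}{w}=\int\frac{\Delta K_0}{K_0}\,d\nu_y .
\]
Hence $\EE\tau^2\le C\eps_s$, by Jensen's inequality.

Finally, $\varphi K\le Cw_0k_x/\int_Mw_0^2$. So \eqref{eq-ibp} remains valid for $Y=\nabla d_x$, with the divergence understood as a measure. By \eqref{eq-lap}, \eqref{eq-energy} and the first identity in \eqref{eq-moments},
\[
Q\,\EE\la\nabla b,\nabla d_x\ra\ge Q-C\eps_s+\EE\la\omega,\nabla d_x-\nabla b\ra .
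\]
Since $a=|\nabla b-\nabla d_x|^2+2\la\nabla b,\nabla d_x\ra-1$, completing the square yields
\[
\EE a\ge1-C\eps_s-Q^{-2}\EE|\omega|^2\ge1-C\eps_s .
\]
As $|\nabla\log K|^2=Q^2a$, this bounds the remaining term of \eqref{eq-deficit}.
\end{proof}

\subsection{The Hessian of $b$}

From here to the end of Section \ref{sec-volume} we fix $R\ge1$ and a $\Lambda$-admissible pair with deficit $\eps$. The constants $C$, and those implicit in $O(\cdot)$, depend only on $n$, $\Lambda$ and $R$. They arise as products of a bounded number of factors such as $R$, $\cosh R$ and $e^{\Lambda R}$, so each is at most $e^{C(n,\Lambda)R}$. Tensors are measured in the Hilbert--Schmidt norm. Put
\[
T=\Hess b-g+db\otimes db .
\]

\begin{lem}\label{lem-Hessian}
We have $\EE|T|^2+\EE(a-1)^2\le C\eps$. Moreover, each of the means $\EE(a-1)$, $\EE\tr T$ and $\EE\,T(\nabla b,\nabla b)$ is $O(\eps)$.
\end{lem}

\begin{proof}
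Let $\Sigma=\EE|T|^2+\EE(a-1)^2$, which is finite. In this proof $\mathcal E$ denotes any quantity bounded in absolute value by $C(\eps+\sqrt{\eps\Sigma})$.

Apply \eqref{eq-ibp} to $Y=F\nabla b$ and use \eqref{eq-Deltab}. This gives
\[
\EE\la\nabla F,\nabla b\ra=\EE[F\zeta],\qquad\zeta=\tau/Q-\la\nabla b,\omega\ra ,
\]
and $\EE\zeta^2\le C\eps$. We take $F=a-1$, and then $F=\Delta b-Q=Q(a-1)-\tau/Q$. By Cauchy--Schwarz,
\begin{equation}\label{eq-small}
\EE\la\nabla a,\nabla b\ra=\mathcal E,\qquad\EE\la\nabla\Delta b,\nabla b\ra=\mathcal E .
\end{equation}
Since $\nabla a=2T\nabla b+2(1-a)\nabla b$, formula \eqref{eq-ibp} with $Y=\nabla a$ gives
\[
\EE\Delta a=Q\,\EE\la\nabla a,\nabla b\ra-\EE\la\nabla a,\omega\ra=\mathcal E .
\]
Bochner's formula and $\Ric\ge-Q$ now imply
\[
\EE|\Hess b|^2\le Q\,\EE a+\mathcal E .
\]

Let $T_0=\Hess b-ag+db\otimes db$. Then
\[
|T_0|^2=|\Hess b|^2-2a\Delta b+\la\nabla a,\nabla b\ra+Qa^2 .
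\]
By \eqref{eq-Deltab} and $\EE\tau=0$, we have $\EE[a\Delta b]=Q\,\EE a^2+\mathcal E$. So $\EE|T_0|^2\le Q\,\EE[a-a^2]+\mathcal E$, that is,
\begin{equation}\label{eq-Bochner}
\EE|T_0|^2+Q\,\EE(a-1)^2\le Q\,\EE(1-a)+\mathcal E .
\end{equation}
Now $T=T_0+(a-1)g$, and $\EE(1-a)\le\eps/Q^2$ by \eqref{eq-deficit}. Thus $\Sigma\le C(\eps+\sqrt{\eps\Sigma})$, which gives $\Sigma\le C\eps$ and $\mathcal E=O(\eps)$. Inequality \eqref{eq-Bochner} then also gives $\EE(1-a)\ge-C\eps$. The last two means are handled by \eqref{eq-small} and the identities
\[
\tr T=n(a-1)-\tau/Q,\qquad T(\nabla b,\nabla b)=\tfrac12\la\nabla a,\nabla b\ra+(a-1)+(a-1)^2 .\qedhere
\]
\end{proof}

\section{Estimates along the geodesic flow}\label{sec-flow}

We extend $\EE$ to functions of $(x,v)\in X\times SX$ by also averaging over $v\in S_yX$. Write $\gamma=\gamma_v$. For a function $Z$ of $(x,v)$, or of $(x,y)$, let $Z_t$ be its value at $(x,\gamma'(t))$. In particular we write $T_t=T(\gamma'(t),\gamma'(t))$, while $|T|_t$ is the norm of the tensor at $\gamma(t)$. All times satisfy $|t|\le R$.

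Define
\[
f(t)=e^{b_x(\gamma(t))-b_x(y)},\qquad\sigma=f'(0)=\la\nabla b,v\ra,\qquad f_0(t)=\cosh t+\sigma\sinh t .
\]
Then $(f(t),f'(t))$ stays in the rectangle $\mathcal K=[e^{-\Lambda R},e^{\Lambda R}]\times[-\Lambda e^{\Lambda R},\Lambda e^{\Lambda R}]$. By the definition of $T$ we have $f''=f+fT_t$. Hence
\begin{equation}\label{eq-rho}
\rho(t):=f(t)-f_0(t)=\int_0^t\sinh(t-u)f(u)T_u\,du .
\end{equation}
With $J(t)=\big|\int_0^t|T|_u\,du\big|$, this gives
\begin{equation}\label{eq-rhobound}
|\rho(t)|\le C|t|J(t),\qquad|\rho'(t)|\le CJ(t).
\end{equation}
The derivative of $f^2(a_t-1)$ is $2f^2\,T(\nabla b,\gamma')$. Therefore
\begin{equation}\label{eq-c}
f(t)^2(a_t-1)=a_0-1+O(J(t)).
\end{equation}

The geodesic flow preserves the Liouville measure on $SM$, and $K(x,\gamma(t))=K(x,y)f(t)^{-Q}$. So
\begin{equation}\label{eq-shift}
\EE Z_t=\EE\Big[Z_0\,f(-t)^{-Q}\,\frac{\varphi(\gamma(-t))}{\varphi(y)}\Big].
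\end{equation}
In particular $\EE|Z_t|\le C\,\EE|Z_0|$. By Lemma \ref{lem-Hessian},
\begin{equation}\label{eq-J}
\EE J(t)^2\le Ct^2\eps .
\end{equation}

The functions $T(v,v)$, $a-1$ and $\tau$ have size $\sqrt\eps$ in the mean square. The next lemma shows that their contributions to the relevant means are only of size $\eps$.

\begin{lem}\label{lem-cancel}
Let $0\le t\le R$.
\begin{itemize}
\item[(i)] $\EE[f(t)T_t]=O(\eps)$ and $\EE[\sigma f(t)T_t]=O(\eps)$.
\item[(ii)] If $Z$ is $a-1$ or $\tau$, and $\Theta$ is a fixed polynomial, then
\[
\EE[Z_t\,\Theta(f(t))]=\Theta(1)\,\EE Z+O(t\eps).
\]
\end{itemize}
\end{lem}

\begin{proof}
Let $Z$ be any of $T(v,v)$, $a-1$ and $\tau$. Then $\EE Z^2\le C\eps$.

\emph{Step 1. If $\chi$ is bounded and Lipschitz on $\mathbb R$, then $\EE[Z\chi(\sigma)]=O(\eps)$.} Here and in Step 2, the constant is linear in the sum of the supremum and the Lipschitz constant of the test function.

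Write $\nabla b=\sqrt a\,\xi$, with $\xi$ a unit vector. Since $|\sigma-\la\xi,v\ra|\le|a-1|$, replacing $\sigma$ by $\la\xi,v\ra$ changes the mean by $O(\EE|Z||a-1|)=O(\eps)$. By rotational symmetry, there are constants $c_0,c_1,c_2$, depending only on $\chi$ and $n$, such that
\[
\fint\chi(\la\xi,v\ra)\,dv=c_0,\qquad\fint\chi(\la\xi,v\ra)\,T(v,v)\,dv=c_1\tr T+c_2T(\xi,\xi).
\]
Also $|T(\xi,\xi)-T(\nabla b,\nabla b)|\le|T||a-1|$. The claim now follows from Lemma \ref{lem-Hessian} and $\EE\tau=0$.

\emph{Step 2. If $\Phi$ is Lipschitz on $\mathcal K$ and $|u|\le R$, then $\EE[Z\,\Phi(f(u),f'(u))]=O(\eps)$.}

Extend $\Phi$ to $\mathbb R^2$ by composing with the nearest point projection onto $\mathcal K$. By \eqref{eq-rhobound} and \eqref{eq-J}, replacing $(f,f')$ by $(f_0,f_0')$ changes the mean by $O(\EE|Z|J(u))=O(\eps)$. The new factor is a bounded Lipschitz function of $\sigma$, so Step 1 applies.

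\emph{Step 3.} We move the base point to $\gamma(t)$ by means of \eqref{eq-shift}. Under this move, $f(t)$ becomes $1/f(-t)$ and $\sigma$ becomes $f'(-t)/f(-t)$. We have
\[
\Big|\frac{\varphi(\gamma(-t))}{\varphi(y)}-1\Big|\le C\int_0^t|\omega|_{-u}\,du .
\]
So, by Cauchy--Schwarz, omitting the ratio of the weights costs $O(t\eps)$ in each of the means below. For $j=0,1$ we obtain
\[
\EE[\sigma^jf(t)T_t]=\EE\big[T_0\,f'(-t)^jf(-t)^{-j-1-Q}\big]+O(t\eps),
\]
where now $T_0=T(v,v)$. This is $O(\eps)$ by Step 2, which proves (i).

For (ii), put $\widetilde\Theta(p)=\Theta(1/p)p^{-Q}$. Then
\[
\EE[Z_t\Theta(f(t))]=\EE[Z\,\widetilde\Theta(f(-t))]+O(t\eps),
\qquad
\widetilde\Theta(f(-t))=\Theta(1)-\int_0^t\widetilde\Theta'(f(-u))f'(-u)\,du .
\]
Applying Step 2 for each $u$ proves (ii).
\end{proof}

\section{The volume of balls}\label{sec-volume}

\subsection{An almost radial function}

For $y\in X$ define the smooth function
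\[
q_y(z)=\frac n2\int\big(e^{b_x(z)-b_x(y)}-1\big)^2\,d\nu_y(x).
\]
In the hyperbolic model this is $\psi(d(y,z))$, where $\psi(r)=\frac n2(\cosh r-1)^2+\frac12\sinh^2r$. We have
\begin{align*}
\psi'(r)&=n(\cosh r-1)\sinh r+\sinh r\cosh r,\\
m(r)&:=\psi''+Q\coth r\,\psi'=n(n+1)\cosh^2r-n^2\cosh r+(n+1)\sinh^2r\ \ge\ n .
\end{align*}
Put
\[
W(r)=A(r)\psi'(r)=\int_0^rA(t)m(t)\,dt .
\]
For $0<r\le R$ we will use the elementary bounds
\begin{equation}\label{eq-W}
W\ge nV,\qquad rA\le W\le CrA,\qquad|A\sinh r\cosh r-nV|\le Cr^2W .
\end{equation}

For $v\in S_yX$, let $U(r,v)=(q_y\circ\gamma_v)'(r)$ and $P(t,v)=\Delta q_y(\gamma_v(t))$. By \eqref{eq-Deltab}, $\Delta e^b=e^b(na-\tau/Q)$. Hence
\begin{align}
U(r,v)&=n\int(f-1)f'\,d\nu_y,\label{eq-U}\\
P(t,v)&=n\int\Big[\big((n+1)f^2-nf\big)a_t-Q^{-1}f(f-1)\tau_t\Big]d\nu_y,\label{eq-P}
\end{align}
where $f$ is evaluated at $r$ in the first line and at $t$ in the second. We also set
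\[
\Xi_y(r)=A(r)\fint_{S_yX}U(r,v)\,dv-\int_0^rA(t)\fint_{S_yX}P(t,v)\,dv\,dt .
\]
This is the difference of the two sides of \eqref{eq-polar} for $q_y$, with $\theta$ replaced by $1$.

Let $G_y=n\int db\otimes db\,d\nu_y$. By \eqref{eq-moments},
\begin{equation}\label{eq-G}
\int\sigma\,d\nu_y=0,\qquad n\int\sigma^2\,d\nu_y=G_y(v,v),\qquad G_y-g=\int T\,d\nu_y .
\end{equation}
We measure the errors by
\[
e(y,v)^2=\int\Big[|T|_0^2+(a_0-1)^2+\int_0^R\big(|T|_t^2+\tau_t^2\big)\,dt\Big]d\nu_y,
\qquad e(y)^2=\fint_{S_yX}e(y,v)^2\,dv .
\]
Then $|G_y-g|\le e(y,v)$ for every $v$. By Lemma \ref{lem-Hessian} and \eqref{eq-shift},
\begin{equation}\label{eq-e}
\int_Me(y)^2\varphi(y)\,dy\le C\eps .
\end{equation}

\begin{lem}\label{lem-pointwise}
For all $y\in X$, $v\in S_yX$ and $0<r\le R$,
\begin{align}
\big|U(r,v)-\psi'(r)-(G_y(v,v)-1)\sinh r\cosh r\big|&\le Cr^{3/2}e(y,v),\label{eq-Uest}\\
\int_0^rA(t)\big|P(t,v)-m(t)-(\tr G_y-n)\big|\,dt&\le Cr^{1/2}W(r)\,e(y,v),\label{eq-Pest}\\
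|\Xi_y(r)|&\le Cr^{1/2}W(r)\,e(y).\label{eq-Xiest}
\end{align}
\end{lem}

\begin{proof}
By \eqref{eq-G},
\begin{align}
n\int(f_0-1)f_0'\,d\nu_y&=\psi'(r)+(G_y(v,v)-1)\sinh r\cosh r,\label{eq-model1}\\
n\int\big((n+1)f_0^2-nf_0\big)\,d\nu_y&=m(t)+(n+1)(G_y(v,v)-1)\sinh^2t .\label{eq-model2}
\end{align}
Cauchy--Schwarz gives $\int J(t)\,d\nu_y\le t^{1/2}e(y,v)$. Also $|f(t)-1|\le Ct$. By \eqref{eq-rhobound},
\[
(f-1)f'=(f_0-1)f_0'+O(rJ(r)),
\]
and \eqref{eq-Uest} follows.

By \eqref{eq-rhobound} and \eqref{eq-c}, the integrand in \eqref{eq-P} equals
\[
(n+1)f_0^2-nf_0+(a_0-1)+O\big(J(t)+t|a_0-1|+t|\tau_t|\big).
\]
Moreover $n\int(a_0-1)\,d\nu_y=\tr G_y-n$, and
\[
\int_0^rA(t)\,t\int|\tau_t|\,d\nu_y\,dt\le A(r)\,r^{3/2}e(y,v).
\]
Together with \eqref{eq-model2} and \eqref{eq-W}, this proves \eqref{eq-Pest}.

Averaging the two estimates over $v$ gives
\[
\Xi_y(r)=\Big(\frac{\tr G_y}{n}-1\Big)\big(A\sinh r\cosh r-nV\big)+O\big(r^{1/2}W(r)e(y)\big).
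\]
So \eqref{eq-Xiest} follows from \eqref{eq-W}.
\end{proof}

The bound \eqref{eq-Xiest} has size $\sqrt\eps$. After averaging over the center $y$, it improves to size $\eps$.

\begin{lem}\label{lem-mean}
For $0<r\le R$ we have $\big|\int_M\Xi_y(r)\varphi(y)\,dy\big|\le Cr\,W(r)\,\eps$.
\end{lem}

\begin{proof}
Put $\bar a=\EE(a-1)$, which is $O(\eps)$. The mean of $G_y(v,v)-1$ over $y$ and $v$ is $\bar a$. Write
\[
(f-1)f'=(f_0-1)f_0'+(f_0-1)\rho'+f_0'\rho+\rho\rho' .
\]
The factors $f_0(r)-1$ and $f_0'(r)$ are affine in $\sigma$, with coefficients $O(r)$ and $O(1)$ respectively. By \eqref{eq-rho} and Lemma \ref{lem-cancel}(i), the second and third terms have mean $O(r^2\eps)$. So does the fourth, by \eqref{eq-rhobound} and \eqref{eq-J}. With \eqref{eq-model1}, the mean of $U(r,v)$ over $y$ and $v$ is therefore
\[
\psi'(r)+\bar a\sinh r\cosh r+O(r^2\eps).
\]

For $P$, split $a_t$ in \eqref{eq-P} as $1+(a_t-1)$. The same argument, with \eqref{eq-model2}, gives
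\[
n\,\EE\big[(n+1)f^2-nf\big]=m(t)+O(t^2\eps).
\]
Lemma \ref{lem-cancel}(ii) gives
\[
\EE\big[\big((n+1)f^2-nf\big)(a_t-1)\big]=\bar a+O(t\eps),\qquad\EE[f(f-1)\tau_t]=O(t\eps).
\]
So the mean of $P(t,v)$ is $m(t)+n\bar a+O(t\eps)$. Altogether,
\[
\int_M\Xi_y(r)\varphi(y)\,dy=\bar a\,\big(A\sinh r\cosh r-nV\big)+O\big(r^2A(r)\eps\big),
\]
and \eqref{eq-W} finishes the proof.
\end{proof}

\subsection{A differential inequality for the volume deficit}

\begin{proof}[Proof of Theorem \ref{thm-key}]
Fix $y$. The function $\ell(r,v)=1-\theta(r,v)$ takes values in $[0,1]$ and is nondecreasing in $r$. Put
\[
\alpha(r)=\fint_{S_yX}\ell(r,v)\,dv,\qquad D(r)=\frac1{W(r)}\int_0^rA(t)m(t)\alpha(t)\,dt .
\]
Then $0\le D\le1$, and $D(r)\le C_yr^2$ for small $r$ because the metric is smooth. For almost every $r$,
\begin{equation}\label{eq-Dprime}
D'=\frac{W'}{W}(\alpha-D).
\end{equation}
Since $m\ge n$, we also have
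\begin{equation}\label{eq-deltaD}
\delta_R(y)=\frac1{V(R)}\int_0^RA(t)\alpha(t)\,dt\le CD(R).
\end{equation}

Subtracting \eqref{eq-polar} for $q_y$ from the definition of $\Xi_y$, we get for almost every $r$
\[
\Xi_y(r)=A(r)\fint\ell(r,v)U(r,v)\,dv-\int_0^rA(t)\fint\ell(t,v)P(t,v)\,dv\,dt .
\]
If $U$ and $P$ are replaced by $\psi'$ and $m$, the right side becomes $W(\alpha-D)$. We estimate the difference by Lemma \ref{lem-pointwise}, using $\ell(t,v)\le\ell(r,v)$, $\psi'\ge\sinh r\cosh r$ and $W\ge nV$. This gives
\[
\Big|\frac{\Xi_y}{W}-(\alpha-D)\Big|\le2|G_y-g|\,\alpha+Cr^{1/2}\fint\ell(r,v)e(y,v)\,dv .
\]
Since $\ell^2\le\ell$, the last term is at most $C(r\alpha)^{1/2}e(y)$.

Let $c=1/(4n+1)$ and $\vartheta=c/(1-c)=1/(4n)$. Suppose first that $|G_y-g|\le c/4$. By Young's inequality,
\[
\alpha-D\le\frac{\Xi_y}{W}+c\,\alpha+Cr\,e(y)^2 .
\]
Write $\alpha=D+(\alpha-D)$ on the right and use \eqref{eq-Dprime}. We obtain
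\[
\big(W^{-\vartheta}D\big)'\le(1+\vartheta)\,W^{-\vartheta}\,\frac{W'}{W}\Big(\frac{\Xi_y}{W}+Cr\,e(y)^2\Big).
\]
Near $r=0$, the function $W^{-\vartheta}$ is comparable to $r^{-1/4}$, so $W^{-\vartheta}D\to0$ as $r\to0$. The weight
\[
\varkappa(r)=(1+\vartheta)\Big(\frac{W(R)}{W(r)}\Big)^{\vartheta}\frac{W'(r)}{W(r)}
\]
does not depend on $y$, and it satisfies $0\le\varkappa(r)\le Cr^{-5/4}$. By \eqref{eq-Xiest}, the integral below converges absolutely. Integrating from $0$ to $R$, we find
\begin{equation}\label{eq-final}
D(R)\le\int_0^R\varkappa(r)\frac{\Xi_y(r)}{W(r)}\,dr+Ce(y)^2 .
\end{equation}

Suppose next that $|G_y-g|>c/4$. Then $e(y)>c/4$, so $D(R)\le1\le Ce(y)^2$. By \eqref{eq-Xiest}, the integral in \eqref{eq-final} has absolute value at most $Ce(y)\le Ce(y)^2$. Thus \eqref{eq-final} holds for every $y$.

We now integrate \eqref{eq-final} against $\varphi$. By \eqref{eq-deltaD}, Lemma \ref{lem-mean} and \eqref{eq-e},
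\[
\int_M\delta_R\,\varphi\le C\eps\int_0^Rr^{-5/4}\,r\,dr+C\eps\le C\eps .\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{thm-main} and \ref{thm-entropy}}\label{sec-proofs}

\begin{proof}[Proof of Theorem \ref{thm-main}]
If $6n(\log L)/L>1$, the inequality follows from $\delta_R\le1$. Otherwise, apply Theorem \ref{thm-key} to the pair given by Proposition \ref{prop-spectrum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-entropy}]
If $h(X)<Q-\frac12$, both inequalities follow from $\delta_R\le1$. Otherwise, Proposition \ref{prop-entropy} and Theorem \ref{thm-key} give, for each $s\in(h(X),n)$, a probability density $\varphi$ on $M$ such that
\[
\int_M\delta_R\,\varphi\le e^{CR}\eps_s,\qquad|\nabla\log\varphi|\le\Lambda(n).
\]
The left side is at least $\min_M\delta_R$. It is also at least $e^{-\Lambda\diam M}\fint_M\delta_R$. Let $s\downarrow h(X)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-rate}]
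For (i), take $\lambda=\min\{\lambda_1(M),\lambda_*\}$, so that $\cN(\lambda)=1/\vol M$. Take $L=(\log\vol M)/(2Q)$. If $L<2$, then $\log\log\vol M/\log\vol M$ is bounded below in terms of $n$, and there is nothing to prove. If $L\ge2$, Bishop's inequality gives $\cN(\lambda)\beta(L)\le C(\vol M)^{-1/2}$, and Theorem \ref{thm-main} applies.

For (ii), recall that $\lambda_0(X)\le\lambda_*$ by \cite{Ch}. Take $\lambda=\lambda_0(X)$, so that $\cN(\lambda)=0$, and let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-BS}]
For (ii), apply Theorem \ref{thm-main} with $X=M_i$ and use $\beta(L)\le V(L)$. Letting first $i\to\infty$, and then $L\to\infty$ and $\lambda\uparrow\lambda_*$, we obtain \eqref{eq-BS}. Under the hypotheses of (i), for each $\lambda<\lambda_*$ we have $\cN_{M_i}(\lambda)\le1/\vol M_i$ for large $i$. So (i) follows from (ii).

For (iii), assume \eqref{eq-BS} and fix $t\ge1$. Let $\bar p_t(r)$ be the heat kernel of $\HH^n$, which is decreasing in $r$. By Cheeger and Yau \cite{CY}, $p_t(x,\cdot)\ge\bar p_t(d_x)$. The function
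\[
\Delta_t(x):=\int\big(p_t(x,\cdot)-\bar p_t(d_x)\big)=\int_0^\infty|\bar p_t'(r)|\,V(r)\,\delta_r(x)\,dr
\]
has mean tending to zero on $M_i$, by dominated convergence. The lower volume bound and \cite{LY} give $p_t\le C_t$, with $C_t$ independent of $i$. By Bishop's inequality,
\[
p_{2t}(x,x)=\int p_t(x,\cdot)^2\le\bar p_{2t}(0)+2C_t\Delta_t(x).
\]
Since $\cN_{M_i}(\lambda)\le e^{2\lambda t}\fint_{M_i}p_{2t}(x,x)\,dx$, we conclude that
\[
\limsup_{i\to\infty}\cN_{M_i}(\lambda)\le e^{2\lambda t}\,\bar p_{2t}(0)\le C(n)\,e^{-2(\lambda_*-\lambda)t}.
\]
Letting $t\to\infty$ finishes the proof.
\end{proof}

\end{document}
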